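\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ppb}{{\overline{\mathfrak{p}}}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\Sel}{\mathrm{Sel}_{p^\infty}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fr}{\mathrm{Fr}}
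\newcommand{\rec}{\mathrm{rec}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\BF}{\mathcal{BF}}
\newcommand{\Av}{\mathop{\mathrm{Av}}}

\begin{document}

\title{Growth of Selmer groups in split prime $\bZ_p$-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Mazur's growth number conjecture for the two $\bZ_p$-extensions of an imaginary quadratic field $K$ that are ramified at a single prime. The result holds for every non-CM elliptic curve $E/\bQ$ and every good ordinary prime $p\geqslant 5$ split in $K$, provided that $K\not\subset\bQ(E[p])$; Eisenstein primes are allowed. For all but finitely many $p$, the Selmer corank is constant from the third layer on, and the conjecture holds for every $\bZ_p$-extension whose fourth layer is ramified at a single prime. The proof combines a nonvanishing theorem for central $L$-values, uniform in $p$, with the Beilinson--Flach classes of two CM Hida families.
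\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Fix an elliptic curve $E/\bQ$, of conductor $N$, and an imaginary quadratic field $K$, of discriminant $-D_K$. If $p$ is a prime of good ordinary reduction for $E$, and $F_\infty/K$ is a $\bZ_p$-extension with layers $F_m$, the control theorem shows that
\[
{\rm corank}_{\bZ_p}\Sel(E/F_m)=r\cdot p^m+O(1),
\]
where the \emph{growth number} $r$ is the corank of $\Sel(E/F_\infty)$ over the Iwasawa algebra. Mazur \cite[\S18]{Mazur} conjectured that $r=0$ unless $F_\infty$ is the anticyclotomic extension. For the cyclotomic extension this is a theorem of Kato \cite{Kato} and Rohrlich \cite{Rohrlich}. It follows that only finitely many $F_\infty$ have $r>0$, but this does not decide the conjecture for any other given extension.

Suppose that
\begin{equation}\label{spl}
\textrm{$p=\pp\ppb$ splits in $K$.}\tag{spl}
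\end{equation}
Then $K$ has two more distinguished $\bZ_p$-extensions: the \emph{split prime} extension $K_\infty$, which is the only one unramified outside $\pp$, and its complex conjugate. We write $K_m$ for the layer of degree $p^m$ of $K_\infty/K$, and set $\Gamma=\Gal(K_\infty/K)$ and $\Lambda=\bZ_p[[\Gamma]]$. Kundu and M\"uller \cite[\S3]{KM} record that Mazur's conjecture is not known in general for $K_\infty$, and they assume it in their formula for the growth of Tate--Shafarevich groups in this tower. See also \cite[\S4]{Lim} and the references there for partial results on the conjecture.

Our main result is the following. Here $\bQ(x(E[p]))$ is the fixed field of the elements of $G_\bQ$ that act on $E[p]$ by $\pm1$.

\begin{ThmA}
Suppose that {\rm(\ref{spl})} holds, and that:
\begin{itemize}
\item $E$ does not have complex multiplication,
\item $p\geqslant 5$ is a prime of good ordinary reduction for $E$,
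\item $K\not\subset\bQ(x(E[p]))$.
\end{itemize}
Then $\Sel(E/K_\infty)$ is $\Lambda$-cotorsion. Equivalently, the corank of $\Sel(E/K_m)$ is bounded independently of $m$.
\end{ThmA}

The last hypothesis holds for every $p$ as soon as some prime factor of $D_K$ does not divide $N$, and in particular under the usual assumption $(N,D_K)=1$. It also holds whenever $G_\bQ\to{\rm Aut}(E[p])$ is surjective, since the only quadratic subfield of $\bQ(E[p])$ is then ramified at $p$. We do not assume that $E[p]$ is irreducible, and there is no condition on the rank of $E(K)$, on the class number of $K$, or on the splitting of the primes dividing $N$.

The method also gives statements that are uniform in $p$, and it reaches a neighbourhood of $K_\infty$ of prescribed size.

\begin{ThmB}
Suppose that $E$ does not have complex multiplication. Then $E(K_\infty)$ is finitely generated for every prime $p$ split in $K$, whatever the reduction of $E$ at $p$. Moreover, for all but finitely many split primes $p$:
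\begin{enumerate}
\item $E(K_\infty)=E(K_3)$.
\item If $p$ is ordinary for $E$, the corank of $\Sel(E/K_m)$ is constant for $m\geqslant 3$.
\item If $p$ is ordinary for $E$, the growth number is zero for every $\bZ_p$-extension $F_\infty/K$ such that $F_4/K$ is unramified at one of the primes above $p$.
\end{enumerate}
\end{ThmB}

The analytic input for both theorems is a nonvanishing result in which the prime is allowed to vary.

\begin{ThmC}
There are only finitely many pairs $(\pp,\chi)$, where $\pp$ is a split prime of $K$ and $\chi$ is a character of the corresponding group $\Gamma$ of conductor $\pp^n$ with $n\geqslant 5$, such that
\[
L(E/K,\chi,1)=0.
\]
\end{ThmC}

For a fixed prime $\pp$, results of this kind are due to Kwon--Sun \cite{KS}, who extended Rohrlich's method of averaging over Galois orbits. Over $\bQ$, statements uniform in $p$ are studied in \cite{Chinta} and \cite{Stab}. When $p$ varies, one cannot rule out that many small primes split completely in $K_m$. We remove them with a mollifier, as Chinta \cite{Chinta} does. We then count the remaining ideals with trivial Artin symbol by taking products, a device familiar from the study of Fermat quotients.

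To pass from Theorem~C to Selmer groups, we need the rank zero case of the Bloch--Kato conjecture for $E$ twisted by $\chi$, at the prime $p$ itself. The theorems of this type proved with Beilinson--Flach classes in \cite{LLZ,KLZ} require the CM form to be $p$-distinguished. That condition fails for every character of $\Gamma$, because these characters are trivial modulo $p$. The classes of the CM family through the trivial character are used in \cite{Castella}, and their integral structure is studied in \cite{BSTW}. In the cases where the two-variable main conjecture is known (see \cite{SU}, for example), Theorem~A could also be deduced from that conjecture and the nonvanishing of $L$-values. Those cases carry hypotheses on $E[p]$ and on $N$.

We work instead at a single point of weight one, with $p$ inverted. There the two local characters at $p$ are distinct, since only one of them is ramified, and we check that nothing more is needed to specialize the explicit reciprocity law of Kings--Loeffler--Zerbes \cite{KLZ}. Rubin's theorem then bounds the strict Selmer group. To recover the full Selmer group we use two global classes, as Bertolini--Darmon--Rotger \cite{BDR} do with the two $p$-stabilizations of a weight one form of level prime to $p$. Our form has only one ordinary stabilization, and the second class comes from the CM family through one of its cyclotomic twists.

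We do not prove Mazur's conjecture for the remaining $\bZ_p$-extensions of $K$, and Theorems~A and~B leave out CM curves. At supersingular and bad primes, and at $p\leqslant 3$, we bound the Mordell--Weil rank but not the Selmer corank.

\section{Central $L$-values}\label{sec:L}

In this section $E/\bQ$ is any elliptic curve, $f$ is its newform, and $p$ is any prime satisfying (\ref{spl}). Reciprocity maps send uniformizers to arithmetic Frobenius elements, and we use them to view a finite order character of $G_K$ as a function on ideles and on ideals. Implied constants may depend on $E$, $K$ and $\epsilon>0$, but \emph{not} on $\pp$ or $n$.

\subsection{Rankin--Selberg values}

Let $\chi$ be a finite order character of $G_K$ that differs from its conjugate under $\Gal(K/\bQ)$. Then $\theta_\chi=\sum_\fa\chi(\fa)q^{\Nm\fa}$ is a newform of weight one. Let $N_\chi$ be its level and $\varepsilon$ its nebentypus. The function $L(E/K,\chi,s)$ is the Rankin--Selberg $L$-function of $f$ and $\theta_\chi$, and its imprimitive version is
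\[
L^{\rm imp}(f,\theta_\chi,s)=L^{(NN_\chi)}(\varepsilon,2s-1)\sum_{k\geqslant 1}a_k(f)a_k(\theta_\chi)k^{-s}.
\]

\begin{lem}\label{lem:conj}
The value $L(E/K,\chi,1)$ vanishes if and only if $L^{\rm imp}(f,\theta_\chi,1)$ does. If it vanishes, so does $L(E/K,\chi^\sigma,1)$ for every $\sigma\in{\rm Aut}(\bC)$.
\end{lem}

\begin{proof}
The two functions have the same Euler factors at $\ell\nmid NN_\chi$. At $\ell\mid NN_\chi$, the factor of the first is computed on the inertia invariants of the tensor product of the two Galois representations, and that of the second on the tensor product of their inertia invariants. All the Frobenius eigenvalues involved have absolute value at most $\ell^{1/2}$, so these factors are finite and nonzero at $s=1$. This proves the first claim.

Since $\varepsilon$ is odd, $L^{(NN_\chi)}(\varepsilon,1)$ is finite and nonzero. By \cite[Thm.~3]{Shimura}, the value at $s=1$ of $\sum_k a_k(f)a_k(\theta_\chi)k^{-s}$, divided by $\pi^2\langle f,f\rangle$, is algebraic and ${\rm Aut}(\bC)$-equivariant in $(f,\theta_\chi)$. The second claim follows.
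\end{proof}

\subsection{Characters of the split prime tower}

Let $\iota:\bZ_p^\times=\cO_{K,\pp}^\times\to\Gamma$ be the restriction of the reciprocity map $\rec$. Its image is the inertia group, which is open, so its kernel is the torsion subgroup of $\bZ_p^\times$. For $j\geqslant 2$ put $\Gamma(j)=\iota(1+p^j\bZ_p)$. Then
\begin{equation}\label{eq:fibre}
\textrm{every fibre of $(\bZ/p^j\bZ)^\times\to\Gamma/\Gamma(j)$ has at most $p$ elements.}
\end{equation}

From now on $n\geqslant 5$ and $Q=p^n$, so that $p\leqslant Q^{1/5}$. Let $\mathfrak{X}$ be the set of characters of $\Gamma$ of conductor $\pp^n$. These are the faithful characters of the cyclic group $\Gamma/\Gamma(n)$, and they form a single orbit under ${\rm Aut}(\bC)$. Writing $\Av$ for the average over $\chi\in\mathfrak{X}$, we have
\begin{equation}\label{eq:orth}
\Av\chi(\gamma)=
\begin{cases}
1&\textrm{if $\gamma\in\Gamma(n)$,}\\
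-1/(p-1)&\textrm{if $\gamma\in\Gamma(n-1)\smallsetminus\Gamma(n)$,}\\
0&\textrm{otherwise.}
\end{cases}
\end{equation}
Let $S_j(Y)$ be the number of integral ideals $\fa$ prime to $\pp$ with $\Nm\fa\leqslant Y$ and $\rec(\fa)\in\Gamma(j)$.

\begin{lem}\label{lem:count}
For $Y\geqslant Q^{1/20}$ we have
\[
S_n(Y)+p^{-1}S_{n-1}(Y)\ll Y^{2/5+\epsilon}+YQ^{-4/5}.
\]
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:trivial}
S_j(Y)\ll p\,(1+Y/p^j)
\end{equation}
for all $Y\geqslant 1$. Independently of $\pp$, fix two coprime integral ideals in each ideal class. If $\fa$ is counted by $S_j(Y)$, then $\fa\mathfrak{r}=(a)$ for one of these ideals $\mathfrak{r}$, which we can take prime to $\pp$. We have $|a|^2\ll Y$ and
\[
\iota(a)=\rec(\fa\mathfrak{r})^{-1}\in\rec(\mathfrak{r})^{-1}\Gamma(j).
\]
By (\ref{eq:fibre}), for each $\mathfrak{r}$ the element $a$ lies in one of at most $p$ classes modulo $\pp^j$. Distinct elements of a class are at distance at least $p^{j/2}$ in $\bC$, and (\ref{eq:trivial}) follows.

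As $p/Q\leqslant Q^{-4/5}$, this gives the required bound for $p^{-1}S_{n-1}(Y)$, and also for $S_n(Y)$ when $Y\geqslant Q$. If $Q^{1/20}\leqslant Y<Q$, choose $1\leqslant k\leqslant 20$ with $Y^k\leqslant Q<Y^{k+1}$. The condition $\rec(\fa)\in\Gamma(n)$ is stable under products, so the divisor bound and (\ref{eq:trivial}) give
\[
S_n(Y)^k\ll Y^\epsilon S_n(Y^k)\ll Y^\epsilon p.
\]
Since $p\leqslant Q^{1/5}<Y^{2k/5}$, we conclude that $S_n(Y)\ll Y^{2/5+\epsilon}$.
\end{proof}

\subsection{Root numbers}

Let $\Pi$ be the base change to $K$ of the automorphic representation attached to $f$. It has trivial central character. If $p\nmid N$, then for every $\chi\in\mathfrak{X}$ we have
\begin{equation}\label{eq:stable}
L(s,\Pi_\pp\otimes\chi_\pp)=1,\qquad
\varepsilon(s,\Pi_\pp\otimes\chi_\pp,\psi_\pp)=\varepsilon(s,\chi_\pp,\psi_\pp)^2,
\end{equation}
where $\psi$ is the standard additive character. If $p\mid N$, the same holds once $n$ is large in terms of $E$, by \cite[Prop.~3.8]{JL}. After discarding finitely many pairs $(\pp,n)$, we assume (\ref{eq:stable}) for the rest of this section.

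For $\chi\in\mathfrak{X}$ we can then write
\[
L(E/K,\chi,s)=\sum_{(\fa,\pp)=1}\lambda(\fa)\chi(\fa)\Nm\fa^{1/2-s},
\]
where the $\lambda(\fa)\ll\Nm\fa^\epsilon$ are the Hecke eigenvalues of $\Pi$. The completed function
\[
\xi(\chi,s)=C^{s/2}(2\pi)^{-2s}\Gamma(s)^2L(E/K,\chi,s)
\]
is entire and satisfies $\xi(\chi,s)=w(\chi)\xi(\overline{\chi},2-s)$. Here $C$ does not depend on $\chi\in\mathfrak{X}$, and $Q^2\leqslant C\ll Q^2$.

\begin{lem}\label{lem:root}
Uniformly for $\gamma\in\Gamma$, we have $\Av w(\chi)\chi(\gamma)\ll Q^{-3/10}$.
\end{lem}

\begin{proof}
At a finite place $v\neq\pp$, twisting by the unramified character $\chi_v$ multiplies the local root number by the value of $\chi_v$ at a fixed power of a uniformizer. At infinity $\chi$ is trivial. Together with (\ref{eq:stable}), this gives
\[
w(\chi)=w_0\,\chi(\gamma_0)\,\frac{G(\chi)^2}{Q},\qquad
G(\chi)=\sum_{x\in(\bZ/Q\bZ)^\times}\overline{\chi}(\iota(x))e^{2\pi ix/Q},
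\]
where $\gamma_0\in\Gamma$ and $w_0$, of modulus one, do not depend on $\chi$.

If a character of $\Gamma/\Gamma(n)$ is not faithful, it is trivial on $\Gamma(n-1)$, and its Gauss sum $G(\chi)$ vanishes. We may therefore sum over all characters of $\Gamma/\Gamma(n)$, and orthogonality gives
\[
\Av\chi(\gamma\gamma_0)G(\chi)^2=\frac{p}{p-1}
\sum_{\substack{u\in(\bZ/Q\bZ)^\times\\ \iota(u)\in\gamma\gamma_0\Gamma(n)}}\;\sum_{xy=u}e^{2\pi i(x+y)/Q}.
\]
The inner Kloosterman sum is $O(Q^{1/2})$ with an absolute constant, by \cite{Salie}, and there are at most $p$ values of $u$ by (\ref{eq:fibre}). The average in the statement is thus $O(pQ^{-1/2})=O(Q^{-3/10})$.
\end{proof}

\subsection{The mollified first moment}

Let $\nu$ be the Dirichlet inverse of $\lambda$. It is multiplicative, supported on cube-free ideals, and satisfies $\nu(\fb)\ll\Nm\fb^\epsilon$. Put $X=Q^{3/2}$ and $Z=Q^{1/20}$, and define
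\[
M(\chi)=\sum_{\Nm\fb\leqslant Z}\frac{\nu(\fb)\chi(\fb)}{\Nm\fb^{1/2}}.
\]
Here and below, all ideals are prime to $\pp$.

\begin{prop}\label{prop:moment}
We have $\Av M(\chi)L(E/K,\chi,1)=1+O(Q^{-1/200+\epsilon})$.
\end{prop}

\begin{proof}
Let
\[
\Phi(y)=\frac{1}{2\pi i}\int_{(1)}(2\pi)^{-2u}\Gamma(1+u)^2y^{-u}\frac{du}{u}.
\]
Moving the contour shows that $\Phi(y)=1+O(y^{1/2})$ and $\Phi(y)\ll(1+y)^{-2}$. The functional equation gives $L(E/K,\chi,1)=A(\chi)+w(\chi)B(\chi)$, where
\[
A(\chi)=\sum_\fa\frac{\lambda(\fa)\chi(\fa)}{\Nm\fa^{1/2}}\Phi\Bigl(\frac{\Nm\fa}{X}\Bigr),\qquad
B(\chi)=\sum_\fa\frac{\lambda(\fa)\overline{\chi}(\fa)}{\Nm\fa^{1/2}}\Phi\Bigl(\frac{X\,\Nm\fa}{C}\Bigr).
\]
Since $C/X\ll Q^{1/2}$, applying Lemma~\ref{lem:root} to each term yields
\[
\Av w(\chi)M(\chi)B(\chi)\ll Q^{-3/10}(Q^{1/2}Z)^{1/2+\epsilon}\ll Q^{-1/40+\epsilon}.
\]

Next write $M(\chi)A(\chi)=\sum_\fc b(\fc)\chi(\fc)\Nm\fc^{-1/2}$, with
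\[
b(\fc)=\sum_{\substack{\fa\fb=\fc\\ \Nm\fb\leqslant Z}}\lambda(\fa)\nu(\fb)\Phi\Bigl(\frac{\Nm\fa}{X}\Bigr)
\ll\Nm\fc^\epsilon\Bigl(1+\frac{\Nm\fc}{XZ}\Bigr)^{-2}.
\]
If $\Nm\fc\leqslant Z$, the restriction on $\fb$ is automatic. Up to an error $O(\Nm\fc^{1/2+\epsilon}X^{-1/2})$, the coefficient $b(\fc)$ is then $1$ for $\fc=\cO_K$ and $0$ otherwise. These terms contribute $1+O(Z^{1+\epsilon}X^{-1/2})$.

We divide the terms with $\Nm\fc>Z$ into dyadic ranges. By (\ref{eq:orth}) and Lemma~\ref{lem:count}, their contribution to the average is
\begin{align*}
&\ll\sum_{Y=2^iZ,\;i\geqslant 1}Y^{-1/2+\epsilon}\bigl(Y^{2/5}+YQ^{-4/5}\bigr)\Bigl(1+\frac{Y}{XZ}\Bigr)^{-2}\\
&\ll Z^{-1/10+\epsilon}+(XZ)^{1/2+\epsilon}Q^{-4/5}.
\end{align*}
Finally, $Z^{-1/10}=Q^{-1/200}$ and $(XZ)^{1/2}Q^{-4/5}=Q^{-1/40}$.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Once $Q$ exceeds a bound depending only on $E$ and $K$, Proposition~\ref{prop:moment} shows that $L(E/K,\chi,1)\neq0$ for some $\chi\in\mathfrak{X}$. By Lemma~\ref{lem:conj}, the same then holds for all $\chi\in\mathfrak{X}$. This leaves finitely many pairs $(\pp,n)$, and each of them accounts for finitely many characters.
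\end{proof}

\section{Selmer groups of finite order twists}\label{sec:BK}

In this section $E$ does not have complex multiplication, and $p\geqslant 5$ is a prime of good ordinary reduction satisfying (\ref{spl}). We fix embeddings of $\overline{\bQ}$ into $\bC$ and $\overline{\bQ}_p$, and a sufficiently large finite extension $L/\bQ_p$ with ring of integers $\cO$. Put $V=T_pE\otimes_{\bZ_p}L$. There is an exact sequence of $G_{\bQ_p}$-modules
\[
0\longrightarrow V^+\longrightarrow V\longrightarrow V^-\longrightarrow0,
\]
where $V^-$ is the unramified line on which Frobenius acts by the unit root $\alpha$ of $X^2-a_p(f)X+p$. Since $|\alpha|=p^{1/2}$, it is not a root of unity.

Let $\chi:G_K\to\cO^\times$ be a character of finite order and arbitrary conductor. Its local components $\chi_\pp$ and $\chi_\ppb$ are both characters of $G_{\bQ_p}$. We assume that
\begin{equation}\label{reg}
\chi_\pp\neq\chi_\ppb,\tag{reg}
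\end{equation}
but the two characters may be congruent. The representation $W={\rm Ind}_K^\bQ\chi$ is then absolutely irreducible, and its restriction to $G_{\bQ_p}$ is $\chi_\pp\oplus\chi_\ppb$. We identify the cohomology of $V\otimes W$ over $\bQ$ with that of $V\otimes\chi$ over $K$ by Shapiro's lemma.

\subsection{Hida families}

Let $\eta$ be the character of $\Gal(\bQ(\mu_{p^\infty})/\bQ)$ that agrees with $\chi_\ppb$ on inertia, and put $\chi_1=\chi\eta^{-1}$. Then $\chi_1$ is unramified at $\ppb$, and $W=W_1\otimes\eta$ with $W_1={\rm Ind}_K^\bQ\chi_1$. The weight one eigenform
\[
g=\sum_{(\fa,\pp)=1}\chi_1(\fa)q^{\Nm\fa}
\]
has $U_p$-eigenvalue $\chi_1(\ppb)$. It is the specialization at the trivial character of the ordinary cuspidal family $\sum_{(\fa,\pp)=1}\chi_1(\fa)[\rec(\fa)]q^{\Nm\fa}$ over $\cO[[\Gamma]]$; see \cite[\S7]{Hida86}. Let $N_g$ be its tame level, and put $N_f=N$.

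Let $h$ denote either $g$ or the ordinary $p$-stabilization of $f$, which we also write as $f$. Following \cite[\S7.2]{KLZ}, consider the ordinary part of
\[
\varprojlim_rH^1_{\textrm{\'et}}(Y_1(N_hp^r)_{\overline{\bQ}},\bZ_p(1))
\]
and the Hecke algebra acting on it through the dual Hecke operators. Let $M_h$ and $\bT_h$ be their localizations at the maximal ideal attached to $h$, and let $x_h:\bT_h\to\cO$ be the system of eigenvalues of $h$. The maximal ideal may be Eisenstein, and we do not assume that $M_h$ is free over $\bT_h$. We use only that $M_h$ is finitely generated and has the following two properties. The first is the Eichler--Shimura relation, and the second is due to Ohta; see \cite[Thm.~7.2.3]{KLZ}.
\begin{itemize}
\item There is a character $\mathbf{d}:G_\bQ\to\bT_h^\times$ such that $\Fr_\ell^2-T_\ell\Fr_\ell+\mathbf{d}(\Fr_\ell)$ annihilates $M_h$ for all $\ell\nmid N_hp$. Under $x_h$, this polynomial in $\Fr_\ell$ becomes the Hecke polynomial of $h$.
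\item There is an exact sequence $0\to M_h^+\to M_h\to M_h^-\to0$ of $\bT_h[G_{\bQ_p}]$-modules, where $G_{\bQ_p}$ acts on $M_h^\pm$ through a character $\delta^\pm$ with values in $\bT_h^\times$. The character $\delta^-$ is unramified and sends Frobenius to $U_p$, and $\delta^+\delta^-=\mathbf{d}|_{G_{\bQ_p}}$.
\end{itemize}

\begin{lem}\label{lem:fibre}
Taking tensor products along $x_f$ and $x_g$, there are $G_\bQ$-isomorphisms
\[
M_f\otimes_{\bT_f}L\simeq V^{\oplus d},\qquad M_g\otimes_{\bT_g}L\simeq W_1^{\oplus e}
\]
for some integers $d,e\geqslant0$. They identify $M_f^\pm\otimes L$ with $(V^\pm)^{\oplus d}$, and $M_g^+\otimes L$ and $M_g^-\otimes L$ with $\chi_{1,\pp}^{\oplus e}$ and $\chi_{1,\ppb}^{\oplus e}$, respectively.
\end{lem}

\begin{proof}
Let $\rho$ be $V$ if $h=f$, and $W_1$ if $h=g$. By the first property and the Chebotarev density theorem, every $\sigma\in G_\bQ$ satisfies the characteristic polynomial of $\rho(\sigma)$ on $M_h\otimes L$. Since $\rho$ is two-dimensional and absolutely irreducible, the theorem of Boston--Lenstra--Ribet \cite{BLR} says that $M_h\otimes L$ is a direct sum of copies of $\rho$.

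The characters $x_h\circ\delta^\pm$ are the two constituents of $\rho|_{G_{\bQ_p}}$, in the order given in the statement. They are distinct: for $g$ this is (\ref{reg}), and for $f$ only one of them is ramified. Choose $\sigma\in G_{\bQ_p}$ at which they differ. The operator $\sigma-\delta^-(\sigma)$ maps $M_h$ to $M_h^+$, and acts on $M_h^+$ as an element of $\bT_h$ that is nonzero at $x_h$. Hence $M_h^+\otimes L\to M_h\otimes L$ is injective. Its cokernel is $M_h^-\otimes L$, so its image is the whole $(x_h\circ\delta^+)$-eigenspace.
\end{proof}

\subsection{Beilinson--Flach classes}

Let $\Lambda_{\rm cyc}=\bZ_p[[\Gal(\bQ(\mu_{p^\infty})/\bQ)]]$, with $G_\bQ$ acting by the inverse of the tautological character. Put
\[
R=\bT_f\hat\otimes\bT_g\hat\otimes\Lambda_{\rm cyc},\qquad
\bM=M_f\hat\otimes M_g\hat\otimes\Lambda_{\rm cyc},
\]
and
\[
\bM^-=M_f^-\hat\otimes M_g\hat\otimes\Lambda_{\rm cyc},\qquad
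\bM^{-+}=M_f^-\hat\otimes M_g^+\hat\otimes\Lambda_{\rm cyc}.
\]
Let $x:R\to\cO$ be the homomorphism $x_f\otimes x_g\otimes\eta^{-1}$. By Lemma~\ref{lem:fibre},
\begin{equation}\label{eq:special}
\bM\otimes_{R,x}L\simeq(V\otimes W)^{\oplus de},\qquad
\bM^{-+}\otimes_{R,x}L\simeq(V^-\otimes\chi_\pp)^{\oplus de}.
\end{equation}

Let $\mathscr{L}_p$ be Hida's three-variable Rankin--Selberg $p$-adic $L$-function, with the branch through $f$ as the dominant family, normalized as in \cite[\S7.7]{KLZ}. It belongs to an $R$-module $\mathscr{R}$ obtained, up to adjoining roots of unity, as the completed tensor product of three factors: the congruence ideal of that branch, the cuspidal quotient of $\bT_g$, and $\Lambda_{\rm cyc}$. The congruence ideal is a fractional ideal with no pole at the weight two point $x_f$. Evaluation at $x$ therefore defines an $x$-linear map $\mathscr{R}\to L$.

\begin{thm}[Hida, Perrin-Riou]\label{thm:Hida}
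We have
\[
\mathscr{L}_p(x)=\mathcal{E}\cdot\frac{L^{\rm imp}(f,\theta_\chi,1)}{\pi^2\langle f,f\rangle}
\]
for a nonzero algebraic number $\mathcal{E}$.
\end{thm}

\begin{proof}
This is the interpolation formula of \cite{Hida88,PR}. See \cite[Thm.~6.3]{Loeffler} for the present normalization with ramification at $p$ allowed, and \cite[Thm.~1.2]{Castella} for the explicit formula when $\chi$ has $p$-power conductor. Apart from Gauss sums and other nonzero constants, $\mathcal{E}$ is the product of the factors $(1-\chi(v)\alpha^{-1})(1-\chi(v)^{-1}\alpha^{-1})$ over the primes $v\mid p$ at which $\chi$ is unramified. These do not vanish, because $\alpha$ is not a root of unity.
\end{proof}

Fix an integer $c>1$ prime to $6pNN_g$. For $\ell\nmid pNN_g$, let
\[
P_\ell(X)=\prod_{i,j}(1-a_ib_jX)\in(\bT_f\hat\otimes\bT_g)[X],
\]
where $a_1,a_2$ and $b_1,b_2$ are the formal roots of the Hecke polynomials at $\ell$ over $\bT_f$ and $\bT_g$.

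\begin{thm}[Kings--Loeffler--Zerbes]\label{thm:KLZ}
For square-free $m$ prime to $cpNN_g$, there are classes $\BF_m\in H^1(\bQ(\mu_m),\bM)$, unramified outside $mpNN_g$, with the following properties.
\begin{enumerate}
\item For a prime $\ell\nmid mcpNN_g$, the corestriction of $\BF_{m\ell}$ is $Q_\ell(\Fr_\ell^{-1})\BF_m$. Here $\Fr_\ell$ is taken in $\Gal(\bQ(\mu_{mp^\infty})/\bQ)$, and $Q_\ell$ is a Laurent polynomial over $\bT_f\hat\otimes\bT_g$ with
\[
Q_\ell(X)\equiv-X^{-1}P_\ell(X)\pmod{\ell-1}.
\]
\item The image of $\BF_1$ in $H^1(\bQ_p,\bM^-)$ comes from a class $\mathbf{b}\in H^1(\bQ_p,\bM^{-+})$.
\item There is an $R$-linear map ${\rm Col}:H^1(\bQ_p,\bM^{-+})\to\mathscr{R}$ such that
\[
{\rm Col}(\mathbf{b})=u_c\cdot\mathscr{L}_p,
\]
where $u_c(x)$ is a nonzero multiple of $c^2-c\zeta$ for a root of unity $\zeta$.
\end{enumerate}
\end{thm}

\begin{proof}
All references are to \cite{KLZ}. The classes are those of Def.~8.1.1. For (1), see \S5.6 and the proof of Thm.~11.4.1. Part (2) is Prop.~8.1.7. The map ${\rm Col}$ is the big logarithm of Thm.~8.2.8, followed by the pairing with the differentials of Prop.~10.1.1. The big logarithm commutes with the Hecke operators by the functoriality in Thm.~8.2.3. Part (3) is then Thm.~10.2.2.
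\end{proof}

To specialize this theorem without knowing that $\bM$ is flat over $R$, we use the following lemma.

\begin{lem}\label{lem:bc}
The natural map
\[
H^1(\bQ_p,\bM^{-+})\otimes_{R,x}L\longrightarrow H^1(\bQ_p,\bM^{-+}\otimes_{R,x}L)
\]
is an isomorphism.
\end{lem}

\begin{proof}
The group $G_{\bQ_p}$ acts on $\bM^{-+}$ through a character $\delta:G_{\bQ_p}\to R^\times$. There is a bounded complex $\mathcal{C}$ of finitely generated projective $R$-modules such that $\mathcal{C}\otimes_RB$ computes the cohomology of $B(\delta)$, functorially in the finitely generated $R$-module $B$; see \cite[\S\S3.4, 4.2, 4.3]{Nekovar}.

The character $x\circ\delta$ is that of $V^-\otimes\chi_\pp$. It is not trivial, since $\alpha$ is not a root of unity, and it is not cyclotomic, since it has finite order on inertia. By local duality, $\mathcal{C}\otimes_RL$ has cohomology only in degree one. Hence the localization of $\mathcal{C}$ at $\mathfrak{P}=\ker(x)$ is homotopy equivalent to a free $R_{\mathfrak{P}}$-module $H$ placed in degree one. Thus $H^1(\bQ_p,B(\delta))_{\mathfrak{P}}\simeq H\otimes_RB$, functorially in $B$. Taking $B=\bM^{-+}$ and $B=\bM^{-+}\otimes_{R,x}\cO$, we find that both sides of the map in the statement are $H\otimes_R\bM^{-+}\otimes_RL$.
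\end{proof}

For $v\mid p$, the Bloch--Kato subspace is
\[
H^1_f(K_v,V\otimes\chi)=\ker\bigl\{H^1(K_v,V\otimes\chi)\longrightarrow H^1(K_v,V^-\otimes\chi)\bigr\}.
\]
It is a line in a two-dimensional space, and it is the exact annihilator of the line $H^1_f(K_v,V\otimes\chi^{-1})$ under the Tate pairing.

\begin{prop}\label{prop:class}
Suppose that $L(E/K,\chi,1)\neq0$. Then there is an Euler system, in the sense of \cite{Rubin}, for a lattice in $V\otimes W$ over $\bQ$, whose bottom class $z_\pp\in H^1(K,V\otimes\chi)$ satisfies
\[
\loc_\pp(z_\pp)\notin H^1_f(K_\pp,V\otimes\chi),\qquad
\loc_\ppb(z_\pp)\in H^1_f(K_\ppb,V\otimes\chi).
\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:conj} and Theorems~\ref{thm:Hida} and~\ref{thm:KLZ}, the value of ${\rm Col}(\mathbf{b})$ at $x$ is nonzero. Hence $\mathbf{b}$ is nonzero in $H^1(\bQ_p,\bM^{-+})\otimes_RL$. By Lemma~\ref{lem:bc} and (\ref{eq:special}), it has nonzero image in $H^1(\bQ_p,V^-\otimes\chi_\pp)^{\oplus de}$.

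Choose a component in which this image is nonzero. Let $\pi:M_f\hat\otimes M_g\to V\otimes W_1$ be the corresponding projection, and let $z_\pp\in H^1(\bQ,V\otimes W)$ be the corresponding component of the specialization of $\BF_1$. By Theorem~\ref{thm:KLZ}(2), the image of $z_\pp$ in
\[
H^1(\bQ_p,V^-\otimes W)=H^1(\bQ_p,V^-\otimes\chi_\pp)\oplus H^1(\bQ_p,V^-\otimes\chi_\ppb)
\]
is a nonzero element of the first summand. This proves the two local statements.

The image of $\pi$ is compact, so it lies in a $G_\bQ$-stable $\cO$-lattice $T_1$. We obtain classes
\[
\pi(\BF_m)\in\varprojlim_rH^1(\bQ(\mu_{mp^r}),T_1).
\]
Under $\pi$, the polynomial $P_\ell(X)$ becomes $\det(1-X\Fr_\ell\mid T_1)$. This is congruent modulo $\ell-1$ to the polynomial $\det(1-\ell^{-1}X\Fr_\ell\mid T_1)$ in Rubin's definition. By \cite[\S9.6]{Rubin}, the Euler factors of such a system may be multiplied by $-X$ and changed modulo $\ell-1$ without changing the classes with $m=1$. So $\pi(\BF_1)$ extends to an Euler system for $T_1$. Its twist by $\eta$, as in \cite[\S2.4]{Rubin}, is an Euler system for $T_1\otimes\eta$ with bottom class $z_\pp$.
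\end{proof}

\subsection{Vanishing of the Selmer group}

\begin{thm}[Rubin]\label{thm:Rubin}
Let $U$ be an irreducible $L$-linear representation of $G_\bQ$ of dimension greater than one. Suppose that $\dim U/(\tau-1)U=1$ for some $\tau\in G_{\bQ(\mu_{p^\infty})}$, and that a lattice in $U$ carries an Euler system whose bottom class is not torsion. Then every class in $H^1(\bQ,U^*(1))$ that is unramified outside $p$ and trivial at $p$ is zero.
\end{thm}

\begin{proof}
This is \cite[Thm.~2.2.3]{Rubin}, with $p$ inverted.
\end{proof}

\begin{thm}\label{thm:BK}
Assume {\rm(\ref{reg})}, and assume that
\begin{equation}\label{tau}
\textrm{some $\tau_0\in G_\bQ\smallsetminus G_K$ acts on $T_pE$ by $\pm1$ and satisfies $\chi(\tau_0^2)=1$.}\tag{$\tau$}
\end{equation}
If $L(E/K,\chi,1)\neq0$, then $H^1_f(K,V\otimes\chi^{-1})=0$.
\end{thm}

\begin{proof}
We first check that Theorem~\ref{thm:Rubin} applies to $U=V\otimes W$. By Serre's theorem \cite{Serre}, the kernel of $G_\bQ\to{\rm Aut}(W)$ has open image in ${\rm Aut}(T_pE)$. As $W$ is absolutely irreducible, it follows that $U$ is irreducible. It also follows that this kernel contains an element $\tau_1$ acting on $V$ by a unipotent matrix $u\neq1$.

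The element $\tau=\tau_0\tau_1$ has determinant one on $V$, so it fixes $\mu_{p^\infty}$. On $W$ it has trace zero and square $\chi(\tau_0^2)=1$, so its eigenvalues are $1$ and $-1$. Therefore $\tau$ acts on $U$ as $u\oplus(-u)$, and $U/(\tau-1)U$ is a line. The Euler system is provided by Proposition~\ref{prop:class}.

Now let $y\in H^1_f(K,V\otimes\chi^{-1})\subset H^1(\bQ,U^*(1))$. For a finite place $v\nmid p$ we have $H^0(K_v,V\otimes\chi^{\pm1})=0$, because $E$ has finite torsion over every finite extension of $K_v$. By local duality and the Euler characteristic formula, $H^1(K_v,V\otimes\chi^{\pm1})=0$. Global reciprocity thus gives
\[
\langle\loc_\pp(z_\pp),\loc_\pp(y)\rangle+\langle\loc_\ppb(z_\pp),\loc_\ppb(y)\rangle=0.
\]
The second term vanishes, since both of its entries lie in $H^1_f$. The class $\loc_\pp(z_\pp)$ pairs nontrivially with the line $H^1_f(K_\pp,V\otimes\chi^{-1})$, and so $\loc_\pp(y)=0$.

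The hypotheses of this section are symmetric in $\pp$ and $\ppb$. Exchanging the two primes changes $\eta$ and the CM family, and Proposition~\ref{prop:class} then produces a second class $z_\ppb\in H^1(K,V\otimes\chi)$. Pairing with it shows that $\loc_\ppb(y)=0$. By Theorem~\ref{thm:Rubin}, $y=0$.
\end{proof}

\section{Growth numbers}

In this section $E$ does not have complex multiplication, and $p$ satisfies (\ref{spl}).

\subsection{The control theorem}

For a finite abelian extension $F/K$, Shapiro's lemma gives
\begin{equation}\label{eq:decomp}
{\rm corank}_{\bZ_p}\Sel(E/F)=\sum_\chi\dim H^1_f(K,V\otimes\chi^{-1}),
\end{equation}
where $\chi$ runs over the characters of $\Gal(F/K)$.

\begin{lem}\label{lem:control}
Suppose that $E$ has good ordinary reduction at $p$, and let $F_\infty/K$ be a $\bZ_p$-extension. If $H^1_f(K,V\otimes\chi^{-1})=0$ for one finite order character $\chi$ of $\Gal(F_\infty/K)$, then the growth number of $F_\infty$ is zero.
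\end{lem}

\begin{proof}
Let $\mathcal{X}$ be the Pontryagin dual of $\Sel(E/F_\infty)$, and let $r$ be its rank over the Iwasawa algebra. The fibre of $\mathcal{X}$ at any $\overline{\bQ}_p$-valued character has dimension at least $r$. By Mazur's control theorem \cite[Thm.~4.1]{Greenberg}, the maps
\[
\Sel(E/F_m)\longrightarrow\Sel(E/F_\infty)^{\Gal(F_\infty/F_m)}
\]
have finite kernel and cokernel. One of these fibres is therefore dual to $H^1_f(K,V\otimes\chi^{-1})$, and so $r=0$.
\end{proof}

\subsection{Main results}

\begin{prop}\label{prop:tower}
Let $\chi$ be a character of $\Gal(K_m/K)$ that is ramified at $\pp$, and suppose that $L(E/K,\chi,1)\neq0$.
\begin{enumerate}
\item Under the hypotheses of Theorem~A, $H^1_f(K,V\otimes\chi^{-1})=0$.
\item For any split prime $p$, the $\chi$-eigenspace of $E(K_m)\otimes\overline{\bQ}$ is zero.
\end{enumerate}
\end{prop}

\begin{proof}
For $\tau_0\in G_\bQ\smallsetminus G_K$, the number $\chi(\tau_0^2)$ is the value at $\tau_0$ of the composite of $\chi$ with the transfer map. This composite corresponds to the restriction of $\chi$ to the ideles of $\bQ$, which has $p$-power conductor. Hence
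\begin{equation}\label{eq:transfer}
\textrm{$\chi(\tau_0^2)=1$ whenever $\tau_0$ fixes $\mu_{p^\infty}$.}
\end{equation}

For (1), note that (\ref{reg}) holds because $\chi$ is ramified at $\pp$ and not at $\ppb$. Since $K\not\subset\bQ(x(E[p]))$, some $\sigma\notin G_K$ acts on $E[p]$ by $\pm1$. Let $\tau_0$ be a limit point of the sequence $\sigma^{p^k}$. As $p$ is odd, $\tau_0\notin G_K$, and $\tau_0$ acts on $T_pE$ by $\pm1$. It fixes $\mu_{p^\infty}$ by the Weil pairing. So (\ref{tau}) holds by (\ref{eq:transfer}), and Theorem~\ref{thm:BK} applies.

For (2) we use an auxiliary prime. The character $\chi$ differs from its conjugate, so a positive density of primes $\ell=\mathfrak{l}\overline{\mathfrak{l}}$ split in $K$ and satisfy $\chi(\mathfrak{l})\neq\chi(\overline{\mathfrak{l}})$. The ordinary primes for $E$ have density one, and $G_\bQ\to{\rm Aut}(T_\ell E)$ is surjective for large $\ell$ by \cite{Serre}. Choose a prime $\ell\nmid 6Np$ with all these properties.

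The commutator subgroup of ${\rm GL}_2(\bZ_\ell)$ is ${\rm SL}_2(\bZ_\ell)$. Hence the maximal abelian subextension of $\bQ(E[\ell^\infty],\mu_{p^\infty})/\bQ$ is $\bQ(\mu_{\ell^\infty},\mu_{p^\infty})$. This field does not contain $K$, which is unramified at $\ell$ and $p$. So some $\tau_0\notin G_K$ fixes both $E[\ell^\infty]$ and $\mu_{p^\infty}$. By (\ref{eq:transfer}), Theorem~\ref{thm:BK} applies with $\ell$ in place of $p$, and gives $H^1_f(K,V_\ell E\otimes\chi^{-1})=0$. The Kummer map embeds the $\chi$-eigenspace of $E(K_m)\otimes\overline{\bQ}_\ell$ in this group, after extending scalars.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Only finitely many characters of $\Gamma$ have conductor dividing $\pp^4$. By Theorem~C and Proposition~\ref{prop:tower}(1), we have $H^1_f(K,V\otimes\chi^{-1})=0$ for all but finitely many finite order characters $\chi$ of $\Gamma$. The coranks are then bounded by (\ref{eq:decomp}), and $\Sel(E/K_\infty)$ is $\Lambda$-cotorsion by Lemma~\ref{lem:control}.
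\end{proof}

\begin{proof}[Proof of Theorem~B]
By Theorem~C and Proposition~\ref{prop:tower}(2), there is an $m$ such that $E(K_\infty)\otimes\bQ=E(K_m)\otimes\bQ$. By \cite{Serre}, the torsion subgroup of $E(K^{\rm ab})$ is finite, say of order $t$. For $P\in E(K_\infty)$ and $\sigma\in\Gal(K_\infty/K_m)$, the point $\sigma P-P$ is torsion. Hence $tE(K_\infty)\subset E(K_m)$, and $E(K_\infty)$ is finitely generated.

We now exclude the finitely many primes $p$ that divide $6N$ or the class number of $K$, that are at most $t$, that occur in an exceptional pair of Theorem~C, or for which $G_\bQ\to{\rm Aut}(E[p])$ is not surjective. For the other split primes, the $p$-part of the ray class group modulo $\pp^n$ is cyclic of order $p^{n-1}$. So $K_\infty$ is the maximal abelian pro-$p$ extension of $K$ unramified outside $\pp$, and a character of $\Gamma$ of order $p^m>1$ has conductor $\pp^{m+1}$. By Theorem~C,
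\[
\textrm{$L(E/K,\chi,1)\neq0$ for every character $\chi$ of $\Gamma$ of finite order at least $p^4$.}
\]

We can therefore take $m=3$ in the first paragraph. The orbit of a point of $E(K_\infty)$ under the pro-$p$ group $\Gal(K_\infty/K_3)$ has at most $t<p$ elements, so it is a single point. This proves (1).

If $p$ is ordinary, the hypotheses of Theorem~A hold, and (2) follows from Proposition~\ref{prop:tower}(1) and (\ref{eq:decomp}). For (3), we may assume that $F_4/K$ is unramified at $\ppb$. Since a $\bZ_p$-extension is unramified outside $p$, we get $F_4=K_4$. A faithful character $\chi$ of $\Gal(K_4/K)$ is then a character of $\Gal(F_\infty/K)$ with $H^1_f(K,V\otimes\chi^{-1})=0$, and Lemma~\ref{lem:control} completes the proof.
\end{proof}

\begin{rem}
Under the hypotheses of Theorem~A, the cotorsion assumption in \cite[Thm.~A]{KM} can be dropped. The fine Selmer group over $K_\infty$, being a submodule of $\Sel(E/K_\infty)$, is also $\Lambda$-cotorsion. At the other split primes, Theorem~B bounds the coranks of $\Sel(E/K_m)$ provided that the $p$-primary Tate--Shafarevich groups of $E$ over the fields $K_m$ are finite.
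\end{rem}

\end{document}
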